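\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title[Flow exponent for the metric graph GFF]{Flow exponent and finite ramification for the metric graph Gaussian free field in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the level-set above $-h$ of the Gaussian free field on the metric graph of $\Z^d$, $d\in\{3,4,5\}$, which percolates exactly when $h>0$. We prove that the maximal flow per unit area through this set is of order $h^{2(d-1)/(d-2)}$ as $h\downarrow0$. This is the value predicted by Widom's hyperscaling relation, and on $\Z^3$ the exponent is $4$. The main step is to show that critical clusters are finitely ramified: the number of edge-disjoint crossings of an annulus has a stretched exponential tail, uniformly in the scale. We also obtain that the maximal flow per unit area through random interlacements of intensity $u$ on $\Z^3$ is of order $u^2$.
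\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the amount of flow that a level-set of the metric graph Gaussian free field (GFF) can carry near its percolation threshold. We begin with the model. Let $d\ge3$, let $\PP_x$ be the law of a simple random walk $(S_n)_{n\ge0}$ on $\Z^d$ started at $x$, and set
\[
G(x,y):=\frac1{2d}\sum_{n\ge0}\PP_x(S_n=y).
\]
The discrete GFF is the centered Gaussian field $(\phi_x)_{x\in\Z^d}$ with covariance $G$. The metric graph $\widetilde\Z^d$ is obtained by replacing every edge $e$ with a closed interval $I_e$ of unit length. We extend $\phi$ to $\widetilde\Z^d$ by running conditionally independent standard Brownian bridges between the values at the endpoints of each $I_e$. For $h\in\mathbb R$, the level-set above $-h$ is encoded by the edge set
\[
\omega_h:=\{e:\ \phi\ge-h\text{ on all of }I_e\},
\]
which increases with $h$. We write $|\cdot|$ for the $\ell^\infty$ norm, $B(N):=\{x\in\Z^d:|x|\le N\}$, and $\partial B(N)$ for the inner vertex boundary of this box.

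Lupu \cite{Lup} showed that $\omega_h$ percolates if and only if $h>0$, and computed the critical two-point function. In dimensions $d\in\{3,4,5\}$ the phase transition is by now understood in considerable detail.
\begin{itemize}
\item The density of the infinite cluster is of order $h$ (Ding and Wirth \cite{DW}, Drewitz, Pr\'evost and Rodriguez \cite{DPR1}). The correlation length predicted by Weinrib \cite{Wei} is
\[
\xi(h):=h^{-\frac{2}{d-2}},
\]
and \cite{DPR1} confirmed this exponent for $d=3$.
\item The critical one-arm probability is of order $N^{1-d/2}$. The lower bound is in \cite{DW}. The upper bound is due to Cai and Ding \cite{CD2} and, independently for $d=3$, to Drewitz, Pr\'evost and Rodriguez \cite{DPR2}. For $d>6$ the order is $N^{-2}$ instead \cite{CD1}.
\item Pivotal edges have dimension $d/2-1$ \cite{CD3}. Macroscopic clusters have volume of order $N^{1+d/2}$ and capacity of order $N^{d-2}$ \cite{DPR3}, and they have a scaling limit \cite{CD4}.
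\end{itemize}

Let $F_h(N)$ be the maximal number of edge-disjoint paths of $\omega_h$ inside $B(N)$ that join the faces $\{x_1=-N\}$ and $\{x_1=N\}$. This is the maximal flow through the box when each edge of $\omega_h$ can carry one unit. By Menger's theorem it is also the size of a minimal cut between the two faces. Scaling theory predicts that, below the upper critical dimension, a slightly supercritical percolation model has a bounded number of channels in each cell of side $\xi$, so that
\begin{equation}\label{widom}
\text{maximal flow per unit area}\ \approx\ \xi^{-(d-1)}.
\end{equation}
This is the percolation form of Widom's relation for the surface tension \cite{Wid}. In physics it describes the critical current of a superconductor--insulator mixture (see Deutscher and Rappaport \cite{DR}). As far as we know, the exponent of the flow has not been determined for any percolation model on $\Z^3$. Our main result proves \eqref{widom}, up to constant factors, for the metric graph GFF.

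\begin{theorem}\label{thm:flow}
For $d\in\{3,4,5\}$ there exist $c,C>0$ such that for every $h\in(0,1]$, almost surely,
\[
c\,h^{\frac{2(d-1)}{d-2}}\le\liminf_{N\to\infty}\frac{F_h(N)}{N^{d-1}}\le\limsup_{N\to\infty}\frac{F_h(N)}{N^{d-1}}\le C\,h^{\frac{2(d-1)}{d-2}}.
\]
\end{theorem}

The exponent is $4$, $3$ and $8/3$ for $d=3$, $4$ and $5$. For comparison, the density of the infinite cluster only gives the upper bound $Ch$.

The upper bound in Theorem \ref{thm:flow} rests on a property of critical clusters. These are expected to be \emph{finitely ramified}, meaning that a region of any size can be isolated by deleting a bounded number of edges (see Gefen, Aharony, Mandelbrot and Kirkpatrick \cite{GAMK}). Let $M_h(N)$ be the maximal number of edge-disjoint paths of $\omega_h$ from $B(N)$ to $\partial B(2N)$.

\begin{theorem}\label{thm:ram}
For $d\in\{3,4,5\}$ there exist $c,C>0$ such that for all integers $N,k\ge1$ and all $h\le N^{1-d/2}$, and in particular for $h=0$,
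\[
\PP\big(M_h(N)\ge k\big)\le Ce^{-ck^{c}}.
\]
\end{theorem}

Our arguments also settle the corresponding question for Sznitman's random interlacements \cite{Sz1} in three dimensions. Define $F^{\mathrm{RI}}_u(N)$ like $F_h(N)$, using the edges traversed by the interlacement of intensity $u$.

\begin{theorem}\label{thm:RI}
For $d=3$ there exist $c,C>0$ such that for every $u\in(0,\frac12]$, almost surely,
\[
cu^2\le\liminf_{N\to\infty}N^{-2}F^{\mathrm{RI}}_u(N)\le\limsup_{N\to\infty}N^{-2}F^{\mathrm{RI}}_u(N)\le Cu^2.
\]
\end{theorem}

\begin{remark}
By symmetry and Lemma \ref{lem:lupu} below, Theorem \ref{thm:ram} also holds for the clusters of the loop soup of intensity $1/2$ on $\widetilde\Z^d$.
\end{remark}

For Bernoulli percolation, maximal flows were studied by Grimmett and Kesten \cite{GK}, by Kesten \cite{Kes}, and by Chayes and Chayes \cite{CC}, who derived inequalities for the flow exponent. Zhang \cite{Zha} proved that the flow per unit area vanishes at the critical point of $\Z^3$. In the plane, duality turns the flow into a passage time, and \eqref{widom} follows from the work of Chayes, Chayes and Durrett \cite{CCD}. For independent edges, a bound like Theorem \ref{thm:ram} follows from the BK inequality once the crossing probability is bounded away from $1$. The loop soup satisfies such an inequality too (see \cite[Section 3.3]{CD1}), but it only counts crossings that use different \emph{loops}. In low dimensions large clusters contain macroscopic loops, and many edge-disjoint crossings may share one loop. A different argument is therefore needed.

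We build the cut dynamically. We start slightly below criticality, where the annulus is unlikely to be crossed, increase $h$, and reject each edge whose opening would create a crossing. The danger is that every rejection creates new pivotal edges nearby, so that rejections might accumulate explosively. We show that after $n$ rejections the rate of further ones is at most of order $(n+1)^{6/7}N^{d/2-1}$, wherever the rejected edges lie. Since this is sublinear in $n$, the number of rejections stays bounded across the critical window, whose width is $N^{1-d/2}$.

It would be interesting to decide whether the flow per unit area is asymptotic to a constant multiple of $\xi(h)^{1-d}$, and whether that constant is the same in all directions. We do not address this, nor the dimensions $d\ge6$.

\section{Preliminaries}

From now on $d\in\{3,4,5\}$, and
\[
a:=\tfrac{d-2}{2},\qquad b:=d-a=\tfrac{d+2}{2}.
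\]

\subsection{Boxes, edge sets and clusters}
Let $B_x(r):=x+B(r)$. For $A\subset\Z^d$, let $|A|$ be its cardinality and let $\widetilde A$ be the union of $A$ and of the intervals $I_e$ with both endpoints in $A$. Given an edge set $\omega$, a \emph{cluster of $\omega$ in $A$} is the vertex set of a component of the graph on $A$ formed by the edges of $\omega$ with both endpoints in $A$. Singletons are allowed. A $*$-path is a self-avoiding sequence of sites with consecutive $\ell^\infty$-distances equal to $1$.

The \emph{sign clusters} are the components of $\{\phi\neq0\}\subset\widetilde\Z^d$. Let $\omega^\pm$ be the set of edges $e$ such that $\phi$ has no zero on $I_e$. We write $\leftrightarrow$ for connection in $\omega^\pm$, and $\CC_x$ for the cluster of $x$ in $\omega^\pm$. Almost surely, every cluster of $\omega_0$ in $A$ with at least two points is a cluster of $\omega^\pm$ in $A$.

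\subsection{Constants}
The letters $c,C$ denote positive constants that may change from line to line. They depend only on $d$, unless a further dependence is displayed. The constants $K_0,K_1,c_1,v_0$ keep their values.

\subsection{Capacity and random interlacements}
We use standard random walk facts from \cite{LL}. For finite $A$, let $\tau_A$ be the first time the walk is in $A$. For $x\in A$ let $e_A(x):=2d\,\PP_x(S_n\notin A\text{ for all }n\ge1)$, and let $\capa(A):=\sum_{x\in A}e_A(x)$. Then
\[
\PP_x(\tau_A<\infty)=\sum_{y\in A}G(x,y)e_A(y),\quad G(x,y)\asymp(1\vee|x-y|)^{2-d},\quad\capa(B(r))\asymp r^{d-2},
\]
where $\asymp$ means equality up to constant factors. Subtracting the probability of hitting $A$ from a distant sphere, we find an integer $K_1\ge2$ such that for all integers $r\ge1$,
\begin{equation}\label{hit}
\PP_x\big(\tau_A<\tau_{\partial B(K_1r)}\big)\ge c\,r^{2-d}\capa(A),\qquad x\in B(r),\ A\subset B(r).
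\end{equation}

The interlacement of intensity $u$ is a Poisson process of doubly infinite trajectories with intensity measure $u\nu$. Under $\nu$, the trajectories that first enter $A$ at $x$ have mass $e_A(x)$, and they continue from $x$ as simple random walks. The set $\mathcal I^u$ of visited sites satisfies $\PP(\mathcal I^u\cap A=\emptyset)=e^{-u\capa(A)}$.

\subsection{Opening times}\label{sec:times}
We regard the parameter of $\omega_t$ as time. The edge $e=\{x,y\}$ opens at time $U_e:=-\min_{I_e}\phi$. Let $\mathcal G$ be the $\sigma$-field of $(\phi_x)_{x\in\Z^d}$. Given $\mathcal G$, the $U_e$ are independent, and by the reflection principle
\[
\PP(U_e>t\mid\mathcal G)=\exp\big(-2(\phi_x+t)_+(\phi_y+t)_+\big).
\]
Hence the $U_e$ are almost surely distinct, and given $\mathcal G$ the time $U_e$ has hazard rate
\[
\lambda_e(t):=2(\phi_x+\phi_y+2t)\,\one\{\phi_x\wedge\phi_y>-t\}.
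\]

\section{Main tools}

\subsection{Isomorphism theorems}
Let $\mathcal L$ be the Brownian loop soup of intensity $1/2$ on $\widetilde\Z^d$. It is a Poisson process of loops, so the loops contained in disjoint regions are independent.

\begin{lemma}[{\cite[Proposition 2.1]{Lup}}]\label{lem:lupu}
One can couple $\mathcal L$ and $\phi$ so that $\phi^2/2$ is the occupation field of $\mathcal L$ and the clusters of $\mathcal L$ are the sign clusters of $\phi$. Given $|\phi|$, the signs of these clusters are independent and uniform.
\end{lemma}

\begin{lemma}\label{lem:RI}
Let $h>0$ and $u=h^2/2$. One can couple a GFF $\psi$ with an independent pair consisting of $\phi$ and an interlacement of intensity $u$, so that almost surely:
\begin{enumerate}
\item $\psi>-h$ on every edge traversed by the interlacement, and on every edge of $\omega^\pm$ whose cluster meets $\mathcal I^u$;
\item every edge on which $\psi<-h$ belongs to $\omega^\pm$, and its cluster avoids $\mathcal I^u$.
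\end{enumerate}
Here $\omega^\pm$ is defined from $\phi$.
\end{lemma}

\begin{proof}
Sznitman's isomorphism \cite{Sz2}, in the metric graph form of \cite[Section 6]{Lup}, gives a coupling with $\frac12(\psi+h)^2=\frac12\phi^2+\Lambda^u$, where $\Lambda^u$ is the local time of the interlacement. The set $\{\Lambda^u>0\}$ contains every traversed interval, and all its components are unbounded. The components of $\{\psi<-h\}$ are bounded, because the sign clusters of $\psi$ are. So $\psi>-h$ on each component of $\{\psi\ne-h\}$ that meets $\{\Lambda^u>0\}$, and every other component is a sign cluster of $\phi$ that avoids $\mathcal I^u$.
\end{proof}

The next lemma compares conditioning on a connection with adding a path. It is a weak form of Werner's switching identity \cite{Wer}, and it follows directly from Dynkin's isomorphism. For $x\ne y$, let $\gamma$ be a random lattice path from $x$ to $y$, independent of $\mathcal L$, that equals each such path of $n$ steps with probability $(2d)^{-n-1}/G(x,y)$.

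\begin{lemma}\label{lem:dynkin}
For every decreasing event $\mathsf D$ for edge sets,
\[
\PP(x\leftrightarrow y,\ \omega^\pm\in\mathsf D)\le C\,G(x,y)\,\PP(\omega^\pm\cup\gamma\in\mathsf D).
\]
\end{lemma}

\begin{proof}
Dynkin's isomorphism (see \cite[Section 8.1]{MR}) states that for bounded measurable $\Phi$,
\[
\EE\big[\phi_x\phi_y\Phi(\phi^2/2)\big]=G(x,y)\,\EE\big[\Phi(\phi^2/2+\Lambda)\big].
\]
Here $\Lambda$ is the local time of an independent Brownian path on $\widetilde\Z^d$ from $x$ to $y$, whose successive lattice positions form $\gamma$. It is positive on every interval traversed by $\gamma$. Given $\gamma$, each visit to a site contributes an independent exponential variable of mean $1/(2d)$, so $\EE[(\Lambda_x\Lambda_y)^{-1/2}\mid\gamma]\le C$.

By Lemma \ref{lem:lupu} we may replace $\phi_x\phi_y$ by $|\phi_x\phi_y|\one\{x\leftrightarrow y\}$, after which the identity extends to all $\Phi\ge0$ by monotone convergence. Now take
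\[
\Phi(f)=(4f_xf_y)^{-1/2}\,\one\big\{\{e:f>0\text{ on }I_e\}\in\mathsf D\big\}.\qedhere
\]
\end{proof}

\subsection{Estimates at criticality}
We use three known estimates, valid for all $x,y\in\Z^d$ and $r,s\ge1$:
\begin{align}
\PP(x\leftrightarrow y)&\le C(1\vee|x-y|)^{2-d}&&\text{\cite[Proposition 5.2]{Lup}},\label{two}\\
\PP(\capa(\CC_0)\ge s)&\asymp s^{-1/2}&&\text{\cite[Corollary 1.3]{DPR1}},\label{captail}\\
\PP(0\leftrightarrow\partial B(r))&\le Cr^{-a}&&\text{\cite[Theorem 1.1]{CD2}}.\label{arm}
\end{align}
In \cite{DPR1}, \eqref{captail} is stated for the cluster in the metric graph. Its capacity lies between $\capa(\CC_0)$ and $(2d+1)\capa(\CC_0)$, since it is covered by the intervals incident to $\CC_0$. Summing \eqref{two} gives
\begin{equation}\label{squares}
\EE\sum_{\CC}|\CC|^2\le\sum_{x,y\in B(r)}\PP(x\leftrightarrow y)\le Cr^{2b},
\end{equation}
where $\CC$ ranges over the clusters of $\omega^\pm$ in $B(r)$, or over those of $\omega_0$.

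\subsection{Shifting the level}
The following bounds come from the Cameron--Martin formula. Related differential formulas appear in \cite{DPR1}.

\begin{lemma}\label{lem:shift}
Let $B=B_x(r)$ with $r\ge1$.
\begin{enumerate}
\item If $\Phi\ge0$ depends only on the field on $\widetilde B$, then $\EE\,\Phi(\phi+t)\le e^{Ct^2r^{2a}}\,\EE[\Phi(\phi)^2]^{1/2}$.
\item If $\Phi$ is an increasing function of the edges in $B$ with values in $[0,M]$, then
\[
\sum_e\EE\big[\lambda_e(0)\big(\Phi(\omega_0\cup\{e\})-\Phi(\omega_0)\big)\big]\le CMr^a.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The variable $Z=\sum_ye_B(y)\phi_y$ has variance $\capa(B)\le Cr^{2a}$, and its covariance with $\phi_v$ is $1$ for all $v\in\widetilde B$. So tilting by $D_t=\exp(tZ-t^2\capa(B)/2)$ shifts the field on $\widetilde B$ by $t$. Since $\EE D_t^2=e^{t^2\capa(B)}$, the Cauchy--Schwarz inequality gives (1). In the setting of (2) it gives
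\[
\EE\,\Phi(\omega_t)-\EE\,\Phi(\omega_0)=\EE[\Phi(\omega_0)(D_t-1)]\le M\big(e^{t^2\capa(B)}-1\big)^{1/2}.
\]
Given $\mathcal G$ the edges are independent, and almost surely $\phi$ vanishes at no site. By Russo's formula, the derivative of $\EE[\Phi(\omega_t)\mid\mathcal G]$ at $t=0$ equals $\sum_e\lambda_e(0)\EE[\Phi(\omega_0\cup\{e\})-\Phi(\omega_0)\mid\mathcal G]$. The difference quotients are nonnegative, so Fatou's lemma yields (2).
\end{proof}

\subsection{Decoupling}
We need to decouple events that are not monotone, and we do so by hypercontractivity. See Muirhead \cite{Mui} for the use of maximal correlation in Gaussian percolation.

\begin{lemma}\label{lem:dec}
There is an integer $K_0\ge3$ with the following property. If $r\ge1$, $|x-y|\ge K_0r$, and the events $\mathsf A,\mathsf A'$ depend only on the field on $\widetilde B_x(r)$ and $\widetilde B_y(r)$ respectively, then
\[
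\PP(\mathsf A\cap\mathsf A')\le\big(\PP(\mathsf A)\PP(\mathsf A')\big)^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $V,V'$ be the vectors of values of $\phi$ on $B_x(r)$ and $B_y(r)$. Integrating out the bridges, we have $\PP(\mathsf A\cap\mathsf A')=\EE[f(V)g(V')]$ with $f(V)=\PP(\mathsf A\mid V)$ and $g(V')=\PP(\mathsf A'\mid V')$.

By the Markov property, $\EE[V\mid V']=HV'$ and $\EE[V'\mid V]=H'V$, where the rows of $H$ and $H'$ are hitting distributions of one box from points of the other. Their row sums are at most $CK_0^{2-d}\le1/3$ for $K_0$ large. The squared canonical correlations of $(V,V')$ are the eigenvalues of $HH'$, so all canonical correlations are at most $1/3$. Nelson's hypercontractive inequality \cite{Nel} then gives $\EE[f(V)g(V')]\le\|f(V)\|_{4/3}\|g(V')\|_{4/3}$. This suffices because $0\le f,g\le1$.
\end{proof}

\section{Proof of the lower bound}\label{sec:lower}

We join loop clusters of large capacity by pieces of interlacement trajectories. The use of interlacements as highways at scale $\xi$ goes back to \cite{DPR1}. The first lemma provides the clusters, and its second part will be used in Section \ref{sec:fat}.

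For a box $B$, a \emph{$B$-cluster} is the set of lattice points of a cluster formed by the loops of $\mathcal L$ contained in $\widetilde B$. A $B$-cluster is connected by edges of $\omega^\pm$ inside $B$.

\begin{lemma}\label{lem:hub}
There exists $0<c_1<1\wedge\capa(\{0\})$ such that for every integer $s\ge1$, each of the following has probability at least $c_1$.
\begin{enumerate}
\item Some $B(s)$-cluster has capacity at least $c_1s^{d-2}$.
\item The union of the $B(s)$-clusters visited by an independent walk from $0$, stopped on $\partial B(s)$, has at least $c_1s^b$ points and capacity at least $c_1s^{d-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The origin almost surely lies in a $B(s)$-cluster, so by decreasing $c_1$ we may assume that $s$ is large. By \eqref{captail} and \eqref{arm}, there is an integer $K$ such that for all $n\ge1$ the set
\[
Z:=\{x\in B(n):\ \capa(\CC_x)\ge n^{d-2},\ x\not\leftrightarrow\partial B_x(Kn)\}
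\]
satisfies $\EE|Z|\ge cn^{d-a}=cn^b$. Given the loop cluster of $x$, the remaining loops form a loop soup in its complement, which is dominated by an independent copy of $\mathcal L$. Therefore
\[
\PP(x,y\in Z)\le\PP(x\leftrightarrow y)+\PP\big(\capa(\CC_0)\ge n^{d-2}\big)^2,
\]
and \eqref{captail} and \eqref{squares} give $\EE|Z|^2\le Cn^{2b}$. By the Paley--Zygmund inequality, $|Z|\ge cn^b$ with probability at least $c$.

Take $n=\lfloor s/(K_1(K+1))\rfloor$. Then $\CC_x$ is a $B(s)$-cluster for each $x\in Z$, which proves (1). By \eqref{hit}, the stopped walk visits each such $\CC_x$ with conditional probability at least $c$ given $\mathcal L$. So the number of $x\in Z$ whose cluster is visited has conditional mean at least $c|Z|$. As it is at most $|Z|$, it is at least $c|Z|/2$ with conditional probability at least $c/2$. This proves (2).
\end{proof}

We work in the coupling of Lemma \ref{lem:RI}, with $\phi$ built from a loop soup $\mathcal L$ independent of the interlacement. Fix an integer $r$ and consider the disjoint boxes $D_z:=B_{3rz}(r)$, $z\in\Z^d$. The \emph{hub} $H_z$ is a $D_z$-cluster of capacity at least $\eta r^{d-2}$, chosen by a fixed rule, and $H_z=\emptyset$ if there is none. The hubs are independent. Given $\epsilon>0$, choose $m$ with $(1-c_1)^m\le\epsilon$ and apply Lemma \ref{lem:hub} in $m$ disjoint sub-boxes of $D_z$ of radius $\lfloor r/(4m)\rfloor$. This gives $\eta=\eta(\epsilon)>0$ such that
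\begin{equation}\label{nohub}
\PP(H_z=\emptyset)\le\epsilon\qquad\text{for all }r\ge4m.
\end{equation}

A trajectory \emph{links} $z$ to a neighbor $z'$ if it visits $H_z$ and, after its first visit, reaches $H_{z'}$ before $\partial B_{3rz}(4K_1r)$. The site $z$ is \emph{good} if, for each of its $2d$ neighbors, some trajectory of the interlacement links $z$ to that neighbor. Otherwise $z$ is \emph{bad}. A finite set $\Sigma\subset\Z^d$ is \emph{sparse} if its points are at mutual distance at least $3$ and $\sum_{w\in\Sigma\setminus\{z\}}|z-w|^{-1}\le1$ for all $z\in\Sigma$.

\begin{lemma}\label{lem:sparse}
For every $\delta>0$ there exist $\eta>0$ and $T\ge1$ such that, if $r\ge T$ and $ur^{d-2}\ge T$, then every sparse $\Sigma$ satisfies $\PP(\text{all sites of $\Sigma$ are bad})\le\delta^{|\Sigma|}$.
\end{lemma}

\begin{proof}
Suppose that for each $z$ in a sparse set $\Sigma'$ we are given a set $E_z$ of trajectories that visit $B_{3rz}(4r)$, with $\nu(E_z)\ge\theta r^{d-2}$. The hitting formula gives $\nu(E_z\cap E_w)\le Cr^{d-2}(1\vee|z-w|)^{2-d}$. By the Cauchy--Schwarz inequality,
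\begin{equation}\label{union}
\nu\Big(\bigcup_{z\in\Sigma'}E_z\Big)\ge\frac{\big(\sum_z\nu(E_z)\big)^2}{\sum_{z,w}\nu(E_z\cap E_w)}\ge c\,\theta^2r^{d-2}|\Sigma'|.
\end{equation}

Let $\Sigma_0$ be the set of $z\in\Sigma$ such that $z$ or one of its neighbors has an empty hub. By \eqref{nohub} and independence, $\PP(\Sigma_0=A)\le((2d+1)\epsilon)^{|A|}$ for $A\subset\Sigma$. Condition on the hubs. For $z\in\Sigma\setminus\Sigma_0$ and a neighbor $z'$, the trajectories linking $z$ to $z'$ have mass at least $c\,r^{2-d}\capa(H_z)\capa(H_{z'})\ge c\eta^2r^{d-2}$, by \eqref{hit}. We sum over the choice of one missing link at each such $z$, apply \eqref{union}, and then sum over $A$. This gives
\[
\PP(\text{all sites of $\Sigma$ are bad})\le\big((2d+1)\epsilon+2d\,e^{-c\eta^4ur^{d-2}}\big)^{|\Sigma|}.
\]
Choose first $\epsilon$, which fixes $\eta$, and then $T$.
\end{proof}

The next lemma is a renormalization along binary trees, of the type used by Sznitman \cite{Sz1} and R\'ath \cite{Rat}.

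\begin{lemma}\label{lem:renorm}
There exists $\delta=\delta(d)>0$ such that the conclusion of Lemma \ref{lem:sparse} implies the following. Almost surely, for all large $n$, every $*$-path in $B(3n)$ whose endpoints are at distance at least $2n$ contains at least $n/2$ good sites.
\end{lemma}

\begin{proof}
Let $m_k=100\cdot3^d(k+1)^2$, $L_0=1$ and $L_{k+1}=m_kL_k$. A $k$-block is a set $z+[0,L_k)^d$ with corner $z\in L_k\Z^d$. A $0$-block is bad if its site is bad. A $(k+1)$-block is bad if it contains two bad $k$-blocks whose corners are at least $10L_k$ apart. All other blocks are good.

Unfolding the definition, a bad $k$-block contains a set $\Sigma$ of $2^k$ bad sites indexed by the leaves of a binary tree. For each leaf and each $j<k$, the $2^j$ leaves that split from it inside a $(j+1)$-block are at distance at least $9L_j$ from it. Hence $\Sigma$ is sparse. The number of possible sets $\Sigma$ is at most $\prod_{j<k}m_j^{d2^{k-j}}\le C^{2^k}$. With $\delta=1/(2C)$, a $k$-block is bad with probability at most $2^{-2^k}$. By the Borel--Cantelli lemma, for all large $k$ every $k$-block meeting $B(3L_{k+1})$ is good.

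We claim that a $*$-path which reaches distance $L_k-1$ from its starting point, and meets only good $k$-blocks, has at least
\[
g_k:=\prod_{j<k}(m_j-11\cdot3^d)\ge L_k/2
\]
good sites. This is clear for $k=0$. Take such a path for the index $k+1$, starting at $z$, and stop it at distance $L_{k+1}-1$. It meets at most $3^d$ blocks of level $k+1$. In each of them the union of the bad $k$-blocks has diameter less than $10L_k$, so it meets at most $11$ of the shells $\{w:iL_k\le|w-z|<(i+1)L_k\}$, $0\le i<m_k$. Each remaining shell contains a subpath to which the claim for $k$ applies. This proves the claim.

Finally, if $L_k\le n<L_{k+1}$, a path as in the statement crosses $\lfloor2n/L_k\rfloor\ge n/L_k$ disjoint shells of width $L_k$, and collects at least $L_k/2$ good sites in each.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:flow}]
Take $\delta$ from Lemma \ref{lem:renorm}, take $\eta,T$ from Lemma \ref{lem:sparse}, and let $r=\lceil2Th^{-1/a}\rceil$. Then $r\ge T$ and $ur^{d-2}\ge T$. Let $N$ be large and $n=\lfloor N/(6r)\rfloor$. Let $\Pi$ be a minimal cut between the two faces of $B(N)$ for the level-set $\{\psi\ge-h\}$. Mark $z$ if $B_{3rz}(4K_1r)$ contains an edge of $\Pi$. At most $C|\Pi|$ sites are marked.

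Fix $w\in[-n,n]^{d-2}\cap\Z^{d-2}$ and consider the rectangle $[-3n,3n]\times[-n,n]\times\{w\}$. Suppose that a nearest-neighbor path of good unmarked sites crosses it in the first direction. The corresponding hubs and links contain a lattice path that avoids $\Pi$, and $\psi>-h$ on it by Lemma \ref{lem:RI}(1). Its first coordinate goes from below $-N$ to above $N$, and its other coordinates are at most $3rn+4K_1r<N$ in absolute value. This contradicts the choice of $\Pi$.

By planar duality, the rectangle is therefore crossed in the second direction by a $*$-path of sites that are bad or marked. By Lemma \ref{lem:renorm}, at least $n/2$ of them are marked. Summing over $w$,
\[
|\Pi|\ge cn^{d-1}\ge c\,h^{(d-1)/a}N^{d-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:RI}]
Split the interlacement into two independent ones of intensity $u/2$. The second provides the links. The first provides the hubs: $H_z$ is now the range of one of its trajectories between its first visit to $B_{3rz}(r/2)$ and its next visit to $\partial D_z$, subject to having capacity at least $\eta r$.

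For large $r$, a walk on $\Z^3$ stays within distance less than $r/2$ of its start for $n=\lfloor cr^2\rfloor$ steps with probability at least $3/4$. Moreover,
\[
\capa(\{S_1,\dots,S_n\})\ge\frac{n^2}{\sum_{i,j=1}^nG(S_i,S_j)},\qquad\EE\sum_{i,j=1}^nG(S_i,S_j)\le Cn^{3/2}.
\]
So for a small constant $\eta$, the trajectories that can serve as $H_z$ have $\nu$-mass at least $cr$. By \eqref{union}, the bound on $\PP(\Sigma_0=A)$ in the proof of Lemma \ref{lem:sparse} holds with $\epsilon=e^{-cur}$. The rest of the argument is unchanged, with $r=\lceil C/u\rceil$, and yields a flow of at least $c(N/r)^2$.
\end{proof}

\section{Outline of the proof of the upper bound}

Let $\kappa_z(r,t)$ be the least number of edges whose removal from $\omega_t$ disconnects $B_z(r)$ from $\partial B_z(10r)$. It increases with $t$ and depends only on the field on $\widetilde B_z(10r)$. Set
\[
f(s):=\sup_{r\in\{1,2,4,\dots\}}\PP\big(\kappa_0(r,r^{-a})>s\big).
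\]
Everything reduces to the following tightness statement.

\begin{proposition}\label{prop:tight}
We have $f(s)\to0$ as $s\to\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:ram} assuming Proposition \ref{prop:tight}]
Let $K\ge10K_0$ and $r\ge K$ be powers of $2$, with $K$ fixed, and let $r'=r/K$. Cover $\partial B(3r)$ by at most $m=m(d)$ boxes $B_z(r')$ centered on it. Every path from $B(r)$ to $\partial B(10r)$ joins one of these boxes to the corresponding $\partial B_z(10r')$. Hence
\[
\kappa_0(r,r^{-a})\le\sum_z\kappa_z\big(r',(r')^{-a}\big).
\]
The same holds for a cover of $\partial B(7r)$. If the left-hand side exceeds $ms$, then each of the two sums has a term exceeding $s$. The two centers are at distance at least $4r\ge10K_0r'$, so Lemma \ref{lem:dec} applies. The scales $r<K$ do not contribute to $f(ms)$ once $s$ exceeds the number of edges of $B(10K)$. For such $s$ we get $f(ms)\le m^2f(s)^{3/2}$, that is,
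\[
m^4f(ms)\le\big(m^4f(s)\big)^{3/2}.
\]
By Proposition \ref{prop:tight} we can start at a value $s$ with $m^4f(s)\le1/e$. Then $f(m^js)\le\exp(-(3/2)^j)$ for all $j$, and therefore
\begin{equation}\label{tail}
f(s)\le Ce^{-cs^c}\qquad\text{for all }s\ge0.
\end{equation}

Now let $N\ge100$, the other cases being trivial. Let $r$ be the largest power of $2$ with $r\le N/100$, and cover $\partial B(N)$ by at most $C$ boxes $B_z(r)$ centered on it. For $h\le N^{-a}$ we have $M_h(N)\le\sum_z\kappa_z(r,r^{-a})$, and \eqref{tail} gives the theorem.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm:flow} and \ref{thm:RI} assuming Proposition \ref{prop:tight}]
Let $r$ be the largest power of $2$ with $r\le h^{-1/a}$, and let $N>10r$. A path joining the two faces of $B(N)$ meets the hyperplane $\{x_1=0\}$. It therefore joins $B_z(r)$ to $\partial B_z(10r)$ for some $z\in(\{0\}\times r\Z^{d-1})\cap B(N)$. Hence $F_h(N)\le\sum_z\kappa_z(r,h)$, with the sum over these $z$.

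The field is mixing under lattice shifts, since $G(0,x)\to0$. As $h\le r^{-a}$, the ergodic theorem and \eqref{tail} give, almost surely,
\[
\limsup_{N\to\infty}N^{1-d}F_h(N)\le(2/r)^{d-1}\,\EE\kappa_0(r,h)\le Ch^{(d-1)/a}.
\]
For $d=3$ and $h=\sqrt{2u}$, Lemma \ref{lem:RI}(1) transfers this bound to $F_u^{\mathrm{RI}}$, and $h^4=4u^2$.
\end{proof}

The proof of Proposition \ref{prop:tight} uses the fact that clusters of large diameter have large volume and capacity.

\begin{definition}[crossing cluster, thin set]
For an integer $r\ge1$, an \emph{$r$-crossing cluster at $z$} is a cluster of $\omega^\pm$ in $B_z(10r)$ that meets both $B_z(r)$ and $\partial B_z(10r)$. A set $A$ is \emph{$(r,v)$-thin} if $|A|<vr^b$ or $\capa(A)<vr^{d-2}$. Let $p(r,v)$ be the probability that some $r$-crossing cluster at $0$ is $(r,v)$-thin.
\end{definition}

\begin{proposition}\label{prop:fat}
There exists $v_0\in(0,1)$ such that $p(r,v)\le\sqrt v$ for all $r\ge1$ and $0<v\le v_0$.
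\end{proposition}

With a small power of $v$ in place of $\sqrt v$, which would be enough for us, this follows from a theorem of Drewitz, Pr\'evost and Rodriguez \cite[Theorem 1.1]{DPR3}. For completeness we give a short proof in Section \ref{sec:fat}. A first consequence is that the annulus is unlikely to be crossed at the lower end of the critical window.

\begin{lemma}\label{lem:start}
For every $\epsilon>0$ there exists $T\ge1$ such that for all integers $r\ge1$,
\[
\PP\big(\omega_{-Tr^{-a}}\text{ connects }B(r)\text{ to }\partial B(10r)\big)\le\epsilon.
\]
\end{lemma}

\begin{proof}
Let $h=Tr^{-a}$ and $u=h^2/2$. By symmetry, the probability in question is that of a crossing by edges on which $\psi<-h$. By Lemma \ref{lem:RI}(2), this requires an $r$-crossing cluster at $0$ that avoids the independent set $\mathcal I^u$. By \eqref{squares}, the expected number of crossing clusters that are not $(r,v)$-thin is at most $Cv^{-2}$. Each of them avoids $\mathcal I^u$ with probability at most $e^{-uvr^{d-2}}$. So the probability is at most $\sqrt v+Cv^{-2}e^{-vT^2/2}$. Choose first $v$ and then $T$.
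\end{proof}

In Section \ref{sec:piv} we bound high moments of the number of pivotal edges in a cube. In Section \ref{sec:core} we use these bounds to pass through the critical window and prove Proposition \ref{prop:tight}.

\section{Moments of the number of pivotal edges}\label{sec:piv}

A \emph{cube} is a set $Q=(z+[0,\ell)^d)\cap\Z^d$ whose side $\ell=\ell(Q)$ belongs to $\{1,2,4,\dots\}$ and whose corner $z$ belongs to $\ell\Z^d$. Put $Q^*:=B_z(10\ell)$. If $q\subsetneq Q$ are cubes, then $q^*\subset Q^*\setminus\partial Q^*$. An edge \emph{belongs to $Q$} if its lexicographically smaller endpoint lies in $Q$. Both endpoints then lie in $B_z(\ell)$.

Throughout this section $W\subset\Z^d$ is an arbitrary deterministic set, and no constant depends on it. Later $W$ will be the union of the two sides of the annulus.

\begin{definition}[pivotal edge]\label{def:piv}
Let $e$ belong to $Q$. If $\ell(Q)\ge2$, we say that $e$ is \emph{$Q$-pivotal} for $\omega$ if its endpoints lie in distinct clusters of $\omega$ in $Q^*$, which can be labeled $\CC$ and $\CC'$ so that
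\[
\CC\cap\partial Q^*\neq\emptyset,\qquad\CC\cap W=\emptyset,\qquad\CC'\cap(\partial Q^*\cup W)\ne\emptyset.
\]
If $\ell(Q)=1$, every edge belonging to $Q$ is declared $Q$-pivotal. We set
\[
X_t(Q):=\sum_{e\text{ belonging to }Q}\lambda_e(t)\,\one\{e\text{ is $Q$-pivotal for }\omega_t\}.
\]
\end{definition}

Suppose that a $Q$-pivotal edge belongs to a cube $q\subset Q$. Then it is $q$-pivotal. Indeed, the clusters of its endpoints in $q^*$ are subsets of $\CC$ and $\CC'$, and any path that leaves $q^*$ meets $\partial q^*$. Consequently, for every side $\ell'\le\ell(Q)$,
\begin{equation}\label{subadd}
X_t(Q)\le\sum_{q\subset Q:\ \ell(q)=\ell'}X_t(q).
\end{equation}

\begin{proposition}\label{prop:mom}
For every $T\ge1$, every cube $Q$ and all $|t|\le T\ell(Q)^{-a}$,
\[
\EE\big[X_t(Q)^7\big]\le C(T)\,\ell(Q)^{7a}.
\]
\end{proposition}

We first prove tightness, and then show that \eqref{subadd} and decoupling upgrade tightness to moment bounds. Let
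\[
f_n(s):=\sup_W\ \sup_{Q:\,\ell(Q)=2^n}\PP\big(X_0(Q)>s2^{na}\big).
\]

\begin{lemma}\label{lem:pivtight}
We have $\sup_nf_n(s)\to0$ as $s\to\infty$.
\end{lemma}

\begin{proof}
The case $n=0$ is clear. Let $Q$ have corner $z$ and side $\ell\ge2$, and define
\[
\Psi(\omega):=\ell^{-2b}\sum_{\CC}|\CC|^2\big(1+\one\{\CC\cap W\ne\emptyset\}\big),
\]
where $\CC$ ranges over the clusters of $\omega$ in $Q^*$. This function is increasing, and $\EE\Psi(\omega_0)\le C$ by \eqref{squares}. For $M\ge2$ and $v\le v_0$, let $\mathsf A$ be the event that $\Psi(\omega_0)\le M-1$ and no $\ell$-crossing cluster at $z$ is $(\ell,v)$-thin. By Proposition \ref{prop:fat}, $\PP(\mathsf A^c)\le C/M+\sqrt v$.

Suppose that $\mathsf A$ occurs and that $e$ is $Q$-pivotal for $\omega_0$, with clusters $\CC,\CC'$ as in Definition \ref{def:piv}. Then $\CC$ is an $\ell$-crossing cluster at $z$, so $|\CC|\ge v\ell^b$. If $\CC'$ meets $W$, opening $e$ increases $\ell^{2b}\Psi$ by at least $|\CC|^2$. Otherwise $\CC'$ is also a crossing cluster, and the increase is $2|\CC||\CC'|$. In both cases $\Psi\wedge M$ increases by at least $v^2$.

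Lemma \ref{lem:shift}(2), applied to $\Psi\wedge M$, now gives $v^2\EE[X_0(Q)\one_{\mathsf A}]\le CM\ell^a$. Hence
\[
\PP\big(X_0(Q)>s\ell^a\big)\le\frac CM+\sqrt v+\frac{CM}{v^2s}.
\]
Let $s\to\infty$, and then $M\to\infty$ and $v\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mom}]
The variable $X_t(Q)$ is $X_0(Q)$ evaluated at the field $\phi+t$, and it depends only on the field on $\widetilde{Q^*}$. By Lemma \ref{lem:shift}(1) it suffices to bound the $14$th moment of $X_0(Q)/\ell(Q)^a$. We will show that $\sup_nf_n(s)\le Cs^{-15}$.

Call two cubes of side $\ell'$ \emph{distant} if their corners are at least $10K_0\ell'$ apart. A family of cubes of equal side with no distant pair has at most $m:=(20K_0+1)^d$ members. Since $15a>d$, we can fix $K=2^k$ so large that
\begin{equation}\label{choiceK}
K^d\big(2mK^{-a}\big)^{15}\le\tfrac12 .
\end{equation}
In particular $K^a\ge2m$. Put $J:=2K^d$.

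Let $\ell=\ell(Q)=2^n$ with $n\ge k$, and suppose that $X_0(Q)>s\ell^a$. Among the $K^d$ subcubes $q$ of side $\ell/K$, call those with $X_0(q)>s\ell^a/J$ \emph{heavy}. By \eqref{subadd}, the values of $X_0$ on the heavy cubes add up to more than $s\ell^a/2$. So either two heavy cubes are distant, or some $q$ has $X_0(q)>s\ell^a/(2m)$. Using Lemma \ref{lem:dec} in the first case, we obtain
\begin{equation}\label{rec}
f_n(s)\le K^{2d}f_{n-k}(s/J)^{3/2}+K^df_{n-k}\big(sK^a/(2m)\big).
\end{equation}

Choose $\epsilon>0$ with $K^{2d}J^{45/2}\epsilon^{1/2}\le\frac12$. By Lemma \ref{lem:pivtight}, choose $s_0$ with $\sup_nf_n(s_0/J)\le\epsilon$. We claim that, after increasing $s_0$ if necessary,
\begin{equation}\label{ansatz}
f_n(s)\le\epsilon\,(s_0/s)^{15}\qquad\text{for all }n\ge0\text{ and }s\ge s_0/J.
\end{equation}
For $n<k$ this holds when $s_0$ is large, because $\lambda_e(0)$ has moments of all orders. Let $n\ge k$ and assume \eqref{ansatz} for $n-k$. For $s\le s_0$ the bound follows from the choice of $s_0$. For $s>s_0$, both arguments of $f_{n-k}$ in \eqref{rec} are at least $s_0/J$. The first term is then at most
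\[
K^{2d}J^{45/2}\epsilon^{3/2}(s_0/s)^{45/2}\le\tfrac12\epsilon(s_0/s)^{15},
\]
and the second is at most $\frac12\epsilon(s_0/s)^{15}$ by \eqref{choiceK}. This completes the induction.
\end{proof}

\section{Proof of Proposition \ref{prop:tight}}\label{sec:core}

Let $R\ge4$ be a power of $2$. The scales $1$ and $2$ involve only boundedly many edges and can be ignored. Set
\[
W_1:=B(R),\qquad W_2:=\Z^d\setminus B(10R-1),\qquad W:=W_1\cup W_2,
\]
and define $X_t(Q)$ with this $W$. An edge set \emph{crosses} if it connects $W_1$ to $W_2$. This depends only on its intersection with the set $E$ of edges of $B(10R)$.

Fix $\epsilon>0$, take $T$ from Lemma \ref{lem:start}, and put $t_0=-TR^{-a}$ and $t_1=R^{-a}$. Let $\mathsf A$ be the event that $\omega_{t_0}$ does not cross, so that $\PP(\mathsf A^c)\le\epsilon$.

\subsection{The rejection process}
On $\mathsf A$, examine the edges $e\in E$ with $U_e\in(t_0,t_1]$ in increasing order of $U_e$, as in Kruskal's algorithm. \emph{Reject} $e$ if $\omega_{U_e}$, with the previously rejected edges removed, crosses. Let $\Pi_t$ be the set of edges rejected up to and including time $t$. By induction, $\omega_t\setminus\Pi_t$ never crosses. Hence
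\begin{equation}\label{cutbound}
\kappa_0(R,t_1)\le|\Pi_{t_1}|\qquad\text{on }\mathsf A.
\end{equation}
Let $P_t$ be the set of edges $e\in E\setminus\omega_t$ such that $(\omega_t\setminus\Pi_t)\cup\{e\}$ crosses. On $\mathsf A^c$ we set $\Pi_t=P_t=\emptyset$. An edge $e$ is rejected at time $t\in(t_0,t_1]$ exactly when $U_e=t$ and $e\in P_{t-}$. Write $n_t:=1+|\Pi_t|$.

The set $\Pi_t$ depends on the field in a complicated way. The next lemma bounds the rejection rate using only the size of this set. Let $\mathcal Q_\ell$ be the family of cubes of side $\ell$ that meet $B(10R)$, and let
\[
Y_t:=\sum_{\ell\in\{1,2,4,\dots,R/4\}}\Big(\sum_{Q\in\mathcal Q_\ell}X_t(Q)^7\Big)^{1/7}.
\]

\begin{lemma}\label{lem:whitney}
For all $t\in[t_0,t_1]$ we have $\sum_{e\in P_t}\lambda_e(t)\le Cn_t^{6/7}\,Y_t$.
\end{lemma}

\begin{proof}
We use a Whitney decomposition around the rejected edges. Call a cube $Q$ \emph{clean} if $Q^*$ contains no edge of $\Pi_t$. Subcubes of clean cubes are clean. For $e\in P_t$, let $Q(e)$ be the largest clean cube of side at most $R/4$ to which $e$ belongs. If there is none, let $Q(e)$ be the cube of side $1$ to which $e$ belongs.

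We first count these cubes. If $\ell(Q(e))<R/4$, the cube of twice the side containing $Q(e)$ is not clean. For each side, at most $C|\Pi_t|$ cubes are not clean. Also $|\mathcal Q_{R/4}|\le C$. So for each $\ell$, the family $\mathcal W_\ell\subset\mathcal Q_\ell$ of cubes of side $\ell$ that arise as some $Q(e)$ has at most $Cn_t$ members.

Next we check that $e$ is $Q$-pivotal for $\omega_t$, where $Q=Q(e)$. We may assume $\ell(Q)\ge2$. Then $Q$ is clean, so $\omega_t$ and $\omega_t\setminus\Pi_t$ have the same clusters in $Q^*$. Label the endpoints of $e$ as $y_1,y_2$ so that $y_i$ is connected to $W_i$ in $\omega_t\setminus\Pi_t$. Since this edge set does not cross, the clusters of $y_1$ and $y_2$ in $Q^*$ are distinct, and that of $y_i$ avoids $W_{3-i}$.

The box $Q^*$ has diameter at most $5R$, while $W_1$ and $W_2$ are at distance $9R$. So $Q^*$ misses $W_i$ for some $i$. For this $i$, the cluster of $y_i$ in $Q^*$ reaches $\partial Q^*$ and avoids all of $W$. The cluster of $y_{3-i}$ meets $W_{3-i}$ or $\partial Q^*$. Thus $e$ is $Q$-pivotal.

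By H\"older's inequality,
\[
\sum_{e\in P_t}\lambda_e(t)\le\sum_\ell\sum_{Q\in\mathcal W_\ell}X_t(Q)\le\sum_\ell|\mathcal W_\ell|^{6/7}\Big(\sum_{Q\in\mathcal Q_\ell}X_t(Q)^7\Big)^{1/7}\le Cn_t^{6/7}Y_t.\qedhere
\]
\end{proof}

\subsection{Absence of explosion}

\begin{proof}[Proof of Proposition \ref{prop:tight}]
For $t\in[t_0,t_1]$ and $\ell\le R$ we have $|t|\le T\ell^{-a}$. By Jensen's inequality, Proposition \ref{prop:mom} and $|\mathcal Q_\ell|\le C(R/\ell)^d$,
\begin{equation}\label{EY}
\EE Y_t\le C(T)\sum_\ell(R/\ell)^{d/7}\ell^a\le C(T)R^a.
\end{equation}
The last step uses $a>d/7$, which holds for $d\ge3$.

By Section \ref{sec:times}, each process $\one\{U_e\le t\}-\int_{-\infty}^{t\wedge U_e}\lambda_e(s)\,ds$ is a martingale in the filtration generated by $\mathcal G$ and $(\omega_s)_{s\le t}$. The processes $n_t$ and $P_t$ are adapted to this filtration and piecewise constant. By concavity, a rejection at time $t$ increases $n_t^{1/7}$ by at most $n_{t-}^{-6/7}$. The compensation formula, Lemma \ref{lem:whitney} and \eqref{EY} therefore give
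\begin{align*}
\EE\big[n_{t_1}^{1/7}\big]-1&\le\EE\int_{t_0}^{t_1}n_t^{-6/7}\sum_{e\in P_t}\lambda_e(t)\,dt\\
&\le C\int_{t_0}^{t_1}\EE Y_t\,dt\ \le\ C(T)R^a(t_1-t_0)\ \le\ C(T).
\end{align*}
Together with \eqref{cutbound} and Markov's inequality, this yields
\[
\PP\big(\kappa_0(R,R^{-a})>s\big)\le\epsilon+C(T)s^{-1/7}.
\]
Here $T$ depends on $\epsilon$ but not on $R$. Since $\epsilon$ is arbitrary, the proof is complete.
\end{proof}

\section{Volume and capacity of crossing clusters}\label{sec:fat}

It remains to prove Proposition \ref{prop:fat}. We first treat a cluster that contains two prescribed distant points.

\begin{lemma}\label{lem:pair}
Let $r\ge1$ be an integer, let $v\in(0,c_1]$, and let $x,y\in B(9r)$ satisfy $|x-y|\ge2r$. Let $\mathsf D$ be the event that the cluster of $x$ in $B(10r)$ is $(r,v)$-thin. Then
\[
\PP(x\leftrightarrow y,\ \omega^\pm\in\mathsf D)\le Cr^{2-d}\exp\big(-cv^{-1/b}\big).
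\]
\end{lemma}

\begin{proof}
The event $\mathsf D$ is decreasing, so Lemma \ref{lem:dynkin} applies. Stop $\gamma$ when it first reaches $\partial B_x(r)$, say at $w$. The stopped path has density $G(w,y)/G(x,y)\le C$ with respect to a simple random walk $S$ from $x$ stopped in the same way. So it suffices to show that $\PP(\omega^\pm\cup S\in\mathsf D)\le C\exp(-cv^{-1/b})$, with $S$ independent of $\mathcal L$.

Let $s=\lceil r(v/c_1)^{1/b}\rceil$. Since $d-2\le b$, we have $c_1s^b\ge vr^b$ and $c_1s^{d-2}\ge vr^{d-2}$. If $s=1$, no nonempty set is $(r,v)$-thin, by the choice of $c_1$. Otherwise $r/s\ge cv^{-1/b}$.

For $1\le j\le r/(4s)$, let $x_j$ be the first point of $S$ on $\partial B_x(3js)$. The boxes $B_{x_j}(s)$ are disjoint and contained in $B_x(r)$. Consider the event of Lemma \ref{lem:hub}(2) for the loops in $\widetilde B_{x_j}(s)$ and the walk from $x_j$ until it reaches $\partial B_{x_j}(s)$. By the strong Markov property and the independence of loops in disjoint boxes, this event has conditional probability at least $c_1$ given the outcomes for smaller $j$. If it occurs for some $j$, the cluster of $x$ in $B(10r)$ for $\omega^\pm\cup S$ is not $(r,v)$-thin. Hence $\PP(\omega^\pm\cup S\in\mathsf D)\le(1-c_1)^{\lfloor r/(4s)\rfloor}$.
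\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fat}]
Let $v\le c_1$, $r\ge20$ and $r'=\lfloor r/20\rfloor$. Cover each of $\partial B(3r)$ and $\partial B(7r)$ by at most $C$ boxes $B_z(r')$ centered on it. Except on an event of probability at most $Cp(r',v^2)$, no $r'$-crossing cluster at any of these centers is $(r',v^2)$-thin.

An $r$-crossing cluster at $0$ contains an $r'$-crossing cluster at one of the centers on $\partial B(3r)$, and another at one of the centers on $\partial B(7r)$. Outside the exceptional event, it thus has at least $cv^2r^b$ points in $B(4r)$ and at least as many in $B(8r)\setminus B(6r)$. If it is also $(r,v)$-thin, then the event of Lemma \ref{lem:pair} occurs for at least $cv^4r^{2b}$ pairs $(x,y)$.

The expected number of such pairs is at most $Cr^{d+2}\exp(-cv^{-1/b})$, and $2b=d+2$. By Markov's inequality,
\begin{equation}\label{recfat}
p(r,v)\le Cp(r',v^2)+Cv^{-4}\exp\big(-cv^{-1/b}\big).
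\end{equation}
Choose $v_0\le c_1$ so small that the following two conditions hold for all $v\le v_0$. First, no nonempty set is $(r,v)$-thin when $r<20$. Second, with the constants of \eqref{recfat},
\[
Cv+Cv^{-4}\exp\big(-cv^{-1/b}\big)\le\sqrt v.
\]
The first condition gives $p(r,v)=0$ for $r<20$. If $p(r',v^2)\le v$, then \eqref{recfat} and the second condition give $p(r,v)\le\sqrt v$. The proposition follows by induction on $r$.
\end{proof}

This completes the proofs of Theorems \ref{thm:flow}, \ref{thm:ram} and \ref{thm:RI}.

\end{document}
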